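\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\Z{\mathbb Z}
\def\la{\lambda}

\begin{document}

\title{Extreme values of gapped local alignments:\\
visibility, invisibility,\\ and the Karlin--Altschul law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the optimal local alignment score $M_{m,n}$ of two independent random sequences, for a symmetric integer scoring matrix that favours identical letters and for fixed affine gap costs. We prove the conjectured Karlin--Altschul law $\P(M_{m,n}<t)\approx\exp(-Kmne^{-\la t})$ in the whole logarithmic phase. We also find the range of lengths in which it is valid. There is an exponent $\alpha_*<1/2$ such that the law holds when $\log\min(m,n)/\log(mn)$ stays above $\alpha_*$. Below $\alpha_*$ the alignments counted by the formula become invisible and the law fails. The proof treats high-scoring alignments as competing states of a disordered system, and uses that scores and free energies depend linearly on empirical distributions of finitely many types.
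\end{abstract}

\smallskip
\noindent{\bf AMS 2020 subject classification:} 60G70, 60K35, 82B44, 92D20.

\smallskip
\noindent{\em Keywords:} Local sequence alignment, Gumbel law, disordered systems, stability vectors, Poisson approximation.

\section{Introduction}

When two long biological sequences are compared, some pair of segments will resemble each other by chance. To judge an observed resemblance one has to answer two questions about independent random sequences. The first is how fast the best local alignment score $M_{m,n}$ grows with the lengths $m$ and $n$. The second is how it is distributed around its typical value. Without gaps both answers are known. Karlin and Altschul \cite{KA} put forward the extreme value law
\begin{equation}\label{KAlaw}
\P(M_{m,n}<t)\approx\exp\bigl(-Kmn\,e^{-\la t}\bigr),
\end{equation}
and Dembo, Karlin and Zeitouni \cite{DKZ} proved it. The alignments used in practice \cite{SW} do contain gaps. That \eqref{KAlaw} remains true for them is a long-standing conjecture, supported by simulations \cite{WV,AG}, and gapped BLAST computes its significance values from it \cite{BLAST}.

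With gaps, the first question was answered by Arratia and Waterman \cite{AW}, who found a phase of linear growth and a phase of logarithmic growth, and by Zhang \cite{Zh}, who proved a law of large numbers in the latter. Grossmann and Yakir \cite{GY} identified the decay rate $\la$ on the exponential scale; see also Bundschuh \cite{Bu}, and Chan \cite{Ch} for upper bounds. The known answers to the second question make gaps rare. Neuhauser \cite{Ne} restricts their number, and Siegmund and Yakir \cite{SY} let the cost of opening a gap grow with the threshold $t$. To our knowledge \eqref{KAlaw} has remained open for fixed gap costs. The obstacle is that one pair of segments can be aligned in many ways. The score is then no longer a random walk, and many distant alignments might compete for the optimum.

In this paper we prove \eqref{KAlaw} for fixed gap costs throughout the logarithmic phase. Parts of the proof resemble the treatment of competing states in disordered mean-field models by Iacobelli and K\"ulske \cite{IK}. They linearize the free energy of each state in the empirical distribution of finitely many disorder types. The states whose gradients, or {\em stability vectors}, are extremal are the visible ones, and the Gaussian fluctuations of the empirical distribution determine their weights. We borrow their terminology, and both parts of this idea have analogues here. Visibility of extremal states will show that high-scoring alignments form a single phase. Gaussian fluctuations of types will show that the weight of a score varies slowly, which gives the Gumbel shape. The non-degeneracy that we need is of a different kind from the one assumed in \cite{IK}, and we prove it by a separate argument.

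\subsection{The models: local alignment with affine gap costs}

Let $E$ be a finite alphabet with at least two letters, and let $p$ be a probability on $E$ with full support. The letters $X_i,Y_j$, $i,j\in\Z$, are independent with law $p$. We fix integers $\delta_0\ge0$, $\delta\ge1$ and a symmetric function $s:E\times E\to\Z$ with
\begin{equation}\label{ass}
s(a,a)>0,\qquad 2s(a,b)<s(a,a)+s(b,b)\quad\text{for }a\ne b.
\end{equation}
A {\em pair} $W=(x,y)$ consists of two finite, possibly empty, words. We write $|W|=|x|+|y|$ for its total length and $p(W)=p(x)p(y)$ for the product of the probabilities of its letters. Pairs are concatenated coordinatewise.

\begin{defn}
A {\em path} for $W=(x,y)$ runs from $(0,0)$ to $(|x|,|y|)$ with steps $(1,0)$, $(0,1)$, $(1,1)$. A diagonal step ending at $(i,j)$ earns $s(x_i,y_j)$, and is a {\em match} if $x_i=y_j$. Every maximal run of $\ell$ horizontal steps, or of $\ell$ vertical steps, costs $\delta_0+\delta\ell$. The best score of a path is $S(W)$. A rectangle $V=[i,i']\times[j,j']$ has the {\em content} $(X_{i+1}\cdots X_{i'},Y_{j+1}\cdots Y_{j'})$, whose score we denote by $S(V)$. The {\em local alignment score} is
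\[
M_{m,n}=\max\{S(V):V\subset[0,m]\times[0,n]\}.
\]
\end{defn}

Let $S_n=S([0,n]^2)$ and $\gamma=\lim\E S_n/n=\sup\E S_n/n$. The {\em logarithmic phase} is the case $\gamma<0$, which we assume from now on. For $\gamma>0$ the score $M_{n,n}$ grows linearly \cite{AW}.

The letters $c,C$ denote positive constants that depend on the model and may change from line to line. We record four elementary facts.
\begin{itemize}
\item[(F1)] If a path is cut at a lattice point, its score exceeds the sum of the scores of its parts by $0$ or $\delta_0$. The excess is $0$ if a diagonal step is adjacent to the point. In particular $S(PQ)\ge S(P)+S(Q)$.
\item[(F2)] When a letter is inserted or deleted, a path can be adapted at a loss of at most $C$, without creating a diagonal step. So $S$ changes by at most $C$.
\item[(F3)] A path with $d$ diagonal steps scores at most $Cd-\delta\max(|x|,|y|)$.
\item[(F4)] Put $\|x\|=\frac12\sum_is(x_i,x_i)$. A path with $d$ steps that are not matches scores at most $\|x\|+\|y\|-d/2$.
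\end{itemize}

\subsection{The tilted weight on the level of pairs}

By (F1), the limit $\Lambda(\theta)=\lim\frac1n\log\E e^{\theta S_n}$ exists for $\theta\ge0$ and equals the supremum over $n$. It is convex and tends to infinity with $\theta$. Azuma's inequality gives $\Lambda(\theta)\le\gamma\theta+C\theta^2$. Hence $\Lambda$ has a unique positive zero $\la$, and $\Lambda(\la/2)<0$.

\begin{defn}
The {\em weight} of a pair is $w(W)=p(W)e^{\la S(W)}$. We regard $w$ as a measure on the set of all pairs and put
\[
Z_n=w\{|x|=n\},\qquad G(t)=w\{S=t\},\qquad \varphi(x)=\sum_yp(y)e^{\la S(x,y)}.
\]
\end{defn}

Note that $w(PQ)\ge w(P)w(Q)$ and that $\E\varphi(X_1\cdots X_n)=Z_n$.

\begin{lem}\label{basic}
We have $w\{|x|=u,|y|=v\}\le1$, $Z_{n+n'}\le CZ_nZ_{n'}$, $Z_n\ge c$, and
\begin{equation}\label{ball}
\sum_{|W|=\ell}p(W)e^{\la S(W)/2}\le Ce^{-c\ell}.
\end{equation}
Moreover $G(t)\le C\min\{e^{\la t/2},1+t^2\}$ and $\limsup_{t\to\infty}G(t)>0$.
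\end{lem}

\begin{proof}
By symmetry and (F1),
\[
\bigl(\E e^{\theta S([0,u]\times[0,v])}\bigr)^2\le\E e^{\theta S_{u+v}}\le e^{(u+v)\Lambda(\theta)}.
\]
The choices $\theta=\la$ and $\theta=\la/2$ give the first bound and \eqref{ball}, and these imply the upper bounds on $G$. The numbers $Z_n$ are finite by (F3), and $e^{\la\delta_0}Z_n$ is submultiplicative by (F1). Its growth rate is at least $\Lambda(\la)=0$, so it is at least $1$. Finally, the pairs with $|x|\le n$ have weight at least $cn$ and scores at most $Cn$, so $G(t)$ cannot tend to zero.
\end{proof}

\subsection{Main Theorem}

Let $h$ be the greatest common divisor of $\delta_0$, $\delta$ and the numbers $s(a,a)$, $a\in E$. The balance between the two lengths is measured by
\[
\alpha(m,n)=\frac{\log\min(m,n)}{\log(mn)}\le\frac12.
\]

\begin{thm}\label{main}
Assume \eqref{ass} and $\gamma<0$. There are $\alpha_*\in[0,\frac12)$ and a function $K:\Z\to(0,\infty)$ of period $h$ such that the following holds along every sequence with $m,n\to\infty$.
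\begin{itemize}
\item[(i)] If $\liminf\alpha(m,n)>\alpha_*$, then
\[
\sup_{t\in\Z}\Bigl|\P(M_{m,n}<t)-\exp\bigl(-K(t)\,mn\,e^{-\la t}\bigr)\Bigr|\longrightarrow0.
\]
\item[(ii)] If $\limsup\alpha(m,n)<\alpha_*$, then $\P(M_{m,n}\ge t)\to0$ for every choice of $t=t(m,n)$ that keeps $mne^{-\la t}$ bounded.
\end{itemize}
\end{thm}

\noindent{\bf Comment.} The exponent $\alpha_*$ separates visible alignments from invisible ones. We shall see that the words of a typical pair of score $t$ satisfy $\varphi(x)=e^{(\la\alpha_*+o(1))t}$. In case (ii) the shorter sequence contains no such word.

\begin{cor}\label{cor}
If $h=1$, there is a constant $K>0$ such that, uniformly in $t\in\Z$,
\[
\P(M_{n,n}<t)-\exp(-Kn^2e^{-\la t})\longrightarrow0.
\]
\end{cor}

We obtain neither a closed formula for $K$ nor a rate of convergence, and we do not treat the borderline $\alpha(m,n)\to\alpha_*$.

\subsection{Nucleotide and protein examples}

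The usual nucleotide scores give a fixed reward for a match and a fixed penalty for a mismatch. They satisfy \eqref{ass}, and $h=1$ as soon as the reward and the two gap costs have no common factor. The protein matrix BLOSUM62, on the twenty amino acids, has off-diagonal entries at most $3$ and diagonal entries at least $4$, among them $4$ and $5$. So it satisfies \eqref{ass} with $h=1$. In both cases Corollary \ref{cor} applies to all letter frequencies and gap costs in the logarithmic phase.

\subsection{Strategy of proof, non-degeneracy and concentration}

Section 2 proves the non-degeneracy property: the weight $w$ is exponentially far from a product of weights for the two words. It follows that distant paths rarely compete, and that $G$ and $Z_n$ are bounded. In Section 3 we show that there is only one stability vector, and obtain $\alpha_*$. In Section 4 we show that the weight of the local maxima of score $t$ converges, which gives $K$. Section 5 concludes by Poisson approximation.

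\section{The weight on the level of paths}

Let $\kappa(u,v)$ be the norm of the operator from $L^2(E^v,p)$ to $L^2(E^u,p)$ with kernel $e^{\la S(x,y)/2}$. The square of its Hilbert--Schmidt norm is $w\{|x|=u,|y|=v\}$, which does not decay exponentially for $u=v$. The operator norm does.

\begin{thm}\label{gap}
We have $\kappa(u,v)\le Ce^{-c(u+v)}$.
\end{thm}

\begin{proof}
Put $\kappa_n=\sum_v\kappa(n,v)$, which is finite by (F3). By (F1) the kernel is bounded by a constant times a sum of tensor products of kernels, so $\kappa_{n+n'}\le C\kappa_n\kappa_{n'}$. Either $\kappa_n$ decays exponentially, which proves the theorem because $\kappa$ is symmetric, or $\kappa_n\ge c$ for all $n$. We assume the latter and derive a contradiction.

Let $\mu$ be a law on pairs with two fixed lengths. Write $\mu_1,\mu_2$ for its marginals and $H$ for entropy, and put
\[
\Delta(\mu)=-\E_\mu\log w-H(\mu),\qquad
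\Theta(\mu)=\E_\mu\log w+H(\mu_1)+H(\mu_2).
\]
Then $\Delta\ge0$ by Lemma \ref{basic} and Jensen's inequality, and $\Delta+\Theta$ is the mutual information $I(\mu)$ of the two words. The law of $(a,a)$, with $a$ drawn from $p$, has $\Theta>0$. Therefore
\[
\varrho_*=\inf\{\Delta(\mu)/\Theta(\mu):\Theta(\mu)>0\}
\]
is finite. We construct a law with a smaller ratio.

\smallskip
{\em Step 1: an almost independent pair.} By (F3), for each large $n$ there is $v\le Cn$ with $\kappa(n,v)\ge c/n$. Set the kernel to zero where $S<-\delta n/2$. The new norm $\kappa'$ is still at least $c/n$. Let $f,g\ge0$ be unit vectors that attain it, and define two probability measures by
\[
\pi(x,y)=p(x)f(x)^2\,p(y)g(y)^2,\qquad
\nu=\frac{\sqrt{w\pi}}{\kappa'}\,1_{\{S\ge-\delta n/2\}}.
\]
By Cauchy--Schwarz, every event $\mathcal A$ satisfies
\begin{equation}\label{compare}
\nu(\mathcal A)\le Cn\sqrt{\pi(\mathcal A)},
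\end{equation}
and this remains true if independent randomness is added. Take the $\nu$-expectation of $\log\nu$ and use $\E_\nu\log\pi\le-H(\nu_1)-H(\nu_2)$. This gives $\Delta(\nu)+I(\nu)\le-2\log\kappa'$, and hence
\begin{equation}\label{base}
\Delta(\nu)\le2\log n+C,\qquad\Theta(\nu)\ge-2\log n-C.
\end{equation}
By (F3), the optimal paths of all pairs in the support of $\nu$ have at least $cn$ diagonal steps.

\smallskip
{\em Step 2: insertion.} Fix an integer $k>3\varrho_*+7$ and put $\theta=1/(4k+16)$. Choose $\mu$ with $\Theta(\mu)>0$ and
\[
\varrho:=\Delta(\mu)/\Theta(\mu)<\varrho_*+\theta/(2k).
\]
Let $\mu^r$ be the law of the concatenation of $r$ independent samples of $\mu$, and let $n=\lfloor e^{\theta r\Theta(\mu)}\rfloor$. We let $r\to\infty$. In the rest of this proof constants may depend on $k$ and $\mu$.

Draw $(x,y)$ from $\nu$ and fix an optimal path by a deterministic rule. Let $\omega$ be a uniformly chosen set of $k$ endpoints of its diagonal steps. Insert independent samples of $\mu^r$ at these points. Call the resulting pair $(x',y')$ and its law $\nu'$. By (F1),
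\[
\E_{\nu'}\log w\ge\E_\nu\log w+kr\,\E_\mu\log w.
\]
Let $\omega_1$ be the set of first coordinates of $\omega$. We have $H(\omega_1)\le k\log n$ and
\[
H(\omega_1\mid x,y)=H(\omega\mid x,y)\ge k\log n-C.
\]
So the mutual information of $x$ and $\omega_1$ is at most $C$, and
\[
H(x')\ge H(x'\mid\omega_1)\ge H(\nu_1)+krH(\mu_1)-C.
\]
The same argument applies to $y'$. With \eqref{base} we obtain, for large $r$,
\begin{equation}\label{theta}
\Theta(\nu')\ge kr\Theta(\mu)-3\log n.
\end{equation}
Given $\omega$, the pair $(x',y')$ determines $(x,y)$ and the inserted samples. Hence
\begin{equation}\label{joint}
H(\nu')\ge H(\nu)+krH(\mu)+k\log n-C-H(\omega\mid x',y').
\end{equation}

\smallskip
{\em Step 3: the insertions can be located.} We claim that $H(\omega\mid x',y')=o(\log n)$. A {\em window} of $x'$ or $y'$ is a factor, that is, a block of consecutive letters, with the length of the words inserted there. For the moment draw $(x,y)$ from $\pi$ and insert at deterministic positions. Let $\chi_1$ be the sum of the laws of a window of $x'$, over all places of the window and all choices of the first coordinates of the positions. Define $\chi_2$ likewise for $y'$. Both measures have mass at most $Cn^{k+1}$. Put
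\[
\mathcal T=\{(\xi,\zeta):\mu^r(\xi,\zeta)\ge n^4\chi_1(\xi)\chi_2(\zeta)\},
\]
so that $(\chi_1\otimes\chi_2)(\mathcal T)\le n^{-4}$. Under $\mu^r$, with probability tending to one, we have $\chi_i\le n^{k+2}\mu^r_i$ for $i=1,2$ by Markov's inequality, and $\mu^r\ge e^{rI(\mu)/2}\mu_1^r\otimes\mu_2^r$ by the law of large numbers. Since $e^{rI(\mu)/2}\ge n^{2k+8}$, it follows that $\mu^r(\mathcal T)\to1$.

Call a choice of one window in each word a {\em hit} if the two windows form an element of $\mathcal T$. For deterministic positions, the two windows are independent under $\pi$ as soon as one of them contains no inserted letter. So the $\pi$-probability that some choice of positions produces a hit of this kind is at most $n^{-4}$. By \eqref{compare} its $\nu$-probability tends to zero.

Thus, with probability $1-o(1)$, all $k$ insertions are hits, and both windows of every hit contain inserted letters. In that case there are at most $Cr^2$ hits. Since $r=O(\log n)$,
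\[
H(\omega\mid x',y')\le\log2+k\log(Cr^2)+o(1)\cdot2k\log(Cn)=o(\log n).
\]

Now \eqref{base} and \eqref{joint} give $\Delta(\nu')\le kr\Delta(\mu)-(k-3)\log n$. Together with \eqref{theta},
\[
\limsup_{r\to\infty}\frac{\Delta(\nu')}{\Theta(\nu')}
\le\varrho-\theta\,\frac{k-3-3\varrho}{k-3\theta}\le\varrho-\frac\theta k<\varrho_*,
\]
which is the desired contradiction.
\end{proof}

We use the theorem to compare competing paths. Consider a {\em couple} $(P,Q)$ of pairs, to which we give the weight $w(P)w(Q)$. Place the origin at the junction of $PQ$. Every path for $PQ$ passes through points $(-a,0)$ and $(0,b)$, or through points $(0,-a)$ and $(b,0)$, with $a,b\ge0$. We call such a choice of two points a {\em bypass} of size $a+b$. In the first case the path scores at most $S^{a,b}+2\delta_0$, where
\[
S^{a,b}=S(P_a)+S(\xi,\zeta)+S(Q_b).
\]
Here $\xi$ consists of the last $a$ letters of the first word of $P$, and $\zeta$ of the first $b$ letters of the second word of $Q$. The pairs $P_a,Q_b$ are what remains when these letters are removed. The second case is symmetric, and we use the same notation for it.

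The couple is {\em $A$-pinned}, for $A\ge1$, if $S^{a,b}+2\delta_0<S(P)+S(Q)$ for all bypasses of size larger than $A$. Then $S(PQ)\le S(P)+S(Q)+CA$ by (F2). Moreover, a path that scores at least $S(P)+S(Q)$ visits the closed second and fourth quadrants only within distance $A$ of the origin.

Since we do not yet know that $G$ is bounded, we fix a small constant $\varepsilon_0>0$ and call an integer $t$ {\em $\Gamma$-tame} if $G(t+j)\le\Gamma e^{\varepsilon_0|j|}$ for all $j\in\Z$.

\begin{lem}\label{bypass}
Let $t_1,t_2$ be $\Gamma$-tame. Then
\[
\sum_{S(P)=t_1,\ S(Q)=t_2}p(P)p(Q)\,e^{\la(S(P)+S(Q)+S^{a,b})/2}\le C\Gamma^2e^{-c(a+b)},
\]
where the sum is restricted to couples for which the bypass exists. The couples with these scores that are not $A$-pinned have weight at most $C\Gamma^2e^{-cA}$. Both bounds also hold, with $\Gamma=\sup_nZ_n$, if we prescribe the lengths of the first words of $P$ and $Q$ instead of the scores.
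\end{lem}

\begin{proof}
Let $P$ and $Q$ range over sets $\mathcal P$ and $\mathcal Q$, and put $\mathcal P_a=\{P_a:P\in\mathcal P\}$. The sum equals
\[
\sum_{\xi,\zeta}p(\xi)p(\zeta)f(\xi)e^{\la S(\xi,\zeta)/2}g(\zeta),\qquad
f(\xi)=\sum_{P_a}p(P_a)1_{\{P\in\mathcal P\}}e^{\la(S(P)+S(P_a))/2},
\]
with $g$ defined in the same way from $Q$. Cauchy--Schwarz gives $\|f\|^2\le w(\mathcal P)w(\mathcal P_a)$. By (F2) the score of $P_a$ is within $Ca$ of that of $P$, so $\|f\|^2\le C\Gamma^2(a+1)e^{C\varepsilon_0a}$. For prescribed lengths we have $\|f\|\le\Gamma$. The same holds for $g$, and Theorem \ref{gap} gives the first bound if $\varepsilon_0$ is small. The second follows by Markov's inequality and summation over $a+b>A$.
\end{proof}

The {\em displacement} of two rectangles is the largest distance between corresponding sides.

\begin{lem}\label{overlap}
If $t$ is $\Gamma$-tame, then
\[
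e^{\la t}\sum_{V,V'}\P\bigl(S(V)=t,\ S(V')\ge t\bigr)\le C\Gamma e^{-cA}.
\]
Here $V$ ranges over the rectangles with lower left corner $0$, and $V'$ over the rectangles that meet $V$ and have displacement larger than $A$ from it.
\end{lem}

\begin{proof}
Fix the differences between the four sides, and let $d$ be the displacement. Fix also the value $t'$ of $S(V')$, which lies in $[t,t+Cd]$. For given $d$ there are at most $Cd^4$ such choices. One of the rectangles, say $U$, has $d$ letters at an end of one of its words that are not letters of the other rectangle $U'$. By symmetry let these be its last $d$ letters of $X$, forming a word $\xi$. Let $\zeta_j$ consist of its last $j$ letters of $Y$, and let $U_j$ be $U$ without $\xi$ and $\zeta_j$.

For some $j$ we have $S(U)\le S(U_j)+S(\xi,\zeta_j)+\delta_0$. Averaging over $\xi$ first, we bound $e^{\la t}\P(S(V)=t,S(V')=t')$ by
\[
C\sum_j\E\Bigl[e^{\la S(U')/2}1_{\{|S(U')-t|\le Cd\}}\cdot
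e^{\la S(U_j)/2}1_{\{|S(U_j)-t|\le C(d+j)\}}\,F_j\Bigr],
\]
where $F_j=\E[e^{\la S(\xi,\zeta_j)/2}\mid\zeta_j]$. The variable $F_j$ is independent of the content of $U_j$, and its $L^2$ norm is at most $\kappa(d,j)$. Apply Cauchy--Schwarz jointly to the expectation and to the sum over the shape of $V$. The result is at most
\[
C\Gamma\sum_j(d+j)e^{C\varepsilon_0(d+j)}\kappa(d,j)\le C\Gamma e^{-cd}.
\]
It remains to sum over $d>A$.
\end{proof}

\begin{prop}\label{bounded}
We have $\sup_tG(t)<\infty$ and $\sup_nZ_n<\infty$.
\end{prop}

\begin{proof}
Let $0<\varepsilon\le\varepsilon_0$. By Lemma \ref{basic}, $G(t)e^{-\varepsilon t}$ attains its maximum over $t\ge0$. Let $t$ be a maximizer and put $\Gamma=G(t)$. We bound $\Gamma e^{-\varepsilon t}$ independently of $\varepsilon$. We may assume $\Gamma\ge\sup_{j<0}G(j)$, and then $t$ is $\Gamma$-tame.

Let $\mathcal P$ be the set of pairs of score $t$ in which every subrectangle of score at least $t$ has displacement at most $A$ from the whole. By Lemmas \ref{bypass} and \ref{overlap}, the $A$-pinned couples in $\mathcal P^2$ have weight at least $\Gamma^2/2$ if $A$ is a large constant. Suppose that two such couples have the same concatenation. If one junction lies strictly above and to the right of the other, their distance is at most $A$ by the definition of $\mathcal P$. Otherwise it is at most $A$ by pinning. So concatenation is at most $(2A+1)^2$ to one, and
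\[
\Gamma^2/2\le(2A+1)^2\sum_{0\le j\le CA}G(2t+j)\le C\Gamma e^{\varepsilon t}.
\]
Letting $\varepsilon\downarrow0$ shows that $G$ is bounded.

Consequently $\sum_{j\le n}Z_j\le\sum_{t\le Cn}G(t)\le Cn$. Some $j\le n$ therefore has $Z_j+Z_{n-j}\le C$, and $Z_n\le CZ_jZ_{n-j}\le C$.
\end{proof}

From now on Lemmas \ref{bypass} and \ref{overlap} are used with a constant $\Gamma$.

\section{The weight on the level of the empirical distributions}

The function $\log\varphi(x)$ is the free energy of the second word in the disorder $x$. It is close to a linear function of the empirical distribution of short blocks in $x$. We prove that it concentrates.

\begin{thm}\label{conc}
There is $\alpha_*\in[0,\frac12)$ such that, for every $\eta>0$,
\[
\lim_{t\to\infty}w\bigl\{S=t,\ |\log\varphi(x)-\la\alpha_*t|>\eta t\bigr\}=0.
\]
By symmetry the same holds for $\varphi(y)$.
\end{thm}

The point is to exclude two coexisting phases that are exchanged by swapping $x$ and $y$. Let $\Psi$ be either the score $S$ or a block statistic
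\[
\Psi(x,y)=\sum_{i=0}^{|x|-L}f(x_{i+1}\cdots x_{i+L}),\qquad f:E^L\to\mathbb R.
\]
In the next two lemmas constants may depend on $\Psi$. For $|\theta|\le\la/2$ put $Z_n(\theta)=\sum_{|x|=n}w(W)e^{\theta\Psi(W)}$. By (F1), $C_1Z_n(\theta)$ is submultiplicative for some constant $C_1$. Hence $\Pi(\theta)=\lim\frac1n\log Z_n(\theta)$ exists. It is finite and convex, $\Pi(0)=0$, and
\begin{equation}\label{fekete}
C_1Z_n(\theta)\ge e^{n\Pi(\theta)}.
\end{equation}
The subgradients of $\Pi$ at zero play the role of stability vectors. They form an interval $[b_-,b_+]$, and its extremal points are visible in the following sense.

\begin{lem}\label{visible}
For every $\eta>0$ and either sign,
\[
\liminf_{n\to\infty}w\{|x|=n,\ |\Psi-b_\pm n|\le\eta n\}\ge\frac1{4C_1}.
\]
\end{lem}

\begin{proof}
We treat $b_+$. Choose $\tau>0$ with $e^{-\tau\eta}\sup_nZ_n\le1/(2C_1)$, and then $\eta'\in(0,\eta)$ with $e^{\tau\eta'}\le2$. By \eqref{fekete} and convexity,
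\[
\frac1{C_1}\le\sum_{|x|=n}w(W)\,e^{\tau(\Psi(W)/n-b_+)}.
\]
There is $\theta>0$ with $\Pi(\theta)<\theta(b_++\eta')$. By Chernoff's bound, the pairs with $\Psi>(b_++\eta')n$ therefore contribute $o(1)$ to the sum. Those with $\Psi<(b_+-\eta)n$ contribute at most $1/(2C_1)$. The remaining pairs contribute at most twice their weight.
\end{proof}

We now show that two visible states would make too many mixtures visible. This kind of counting is familiar from one-dimensional systems; compare Bowen \cite{Bo}.

\begin{lem}\label{unique}
We have $b_-=b_+=:b(\Psi)$. For every $\eta>0$, the weight of the pairs with $|x|=n$ and $|\Psi-b(\Psi)n|>\eta n$ is exponentially small in $n$.
\end{lem}

\begin{proof}
Let $n=n_1+n_2$. Take $P$ from the set in Lemma \ref{visible} for $(n_1,b_+)$, and $Q$ from the set for $(n_2,b_-)$. By Lemma \ref{bypass} there are constants $A$ and $c$, independent of $\eta$, such that the $A$-pinned couples among these have weight at least $c$ for large $n_1,n_2$.

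If two such couples have the same concatenation, their junctions lie on one vertical line. They are within distance $A$, because the couple with the smaller value of $S(P)+S(Q)$ is pinned. Also $|\Psi(PQ)-\Psi(P)-\Psi(Q)|\le CA$. Hence
\[
w\{|x|=n,\ |\Psi-n_1b_+-n_2b_-|\le2\eta n\}\ge\frac c{2A+1}.
\]
Suppose $b_-<b_+$. Take $n_1=\lfloor in/J\rfloor$ for $i=1,\dots,J-1$, and $\eta=(b_+-b_-)/(10J)$. The $J-1$ sets are then disjoint for large $n$. Since $J$ is arbitrary, this contradicts Proposition \ref{bounded}. So $\Pi$ is differentiable at zero, and Chernoff's bound gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{conc}]
Let $L\ge2$, and cut a word $x$ into $j$ pieces $x^i$ of length at most $L$. By (F1), $\varphi(x)\le C^j\prod_i\varphi(x^i)$. By (F3), the words $y$ of length at most $CL$ carry at least half of each $\varphi(x^i)$. Concatenating such words gives $\prod_i\varphi(x^i)\le(CL)^j\varphi(x)$. Let $\Psi_L$ be the block statistic with $f=L^{-1}\log\varphi$. Averaging over the $L$ ways to cut $x$ at points spaced by $L$, we get
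\[
|\log\varphi(x)-\Psi_L|\le C|x|\frac{\log L}L+CL.
\]
In view of Lemma \ref{unique} and $Z_n\ge c$, the numbers $b(\Psi_L)$ converge to a limit $b_\varphi$. The exponential bound of that lemma then holds for $\log\varphi(x)$, with $b_\varphi$ in place of $b(\Psi)$. By \eqref{ball} we have $b(S)>0$. A pair of score $t$ has $|x|\ge ct$, so summation over $|x|$ proves the asserted limit with $\la\alpha_*=b_\varphi/b(S)$.

It remains to locate $\alpha_*$, for which we use $\limsup G(t)>0$. By \eqref{ball}, the pairs with $S=t$ and $|W|>t^2$ have weight $o(1)$. Those with $|W|\le t^2$ and $\varphi(x)\le e^{-\eta t}$ have weight at most $(t^2+1)e^{-\eta t}$. So $\alpha_*\ge0$.

Next, since $Z_u\le C$, the words of length $u$ with $\varphi\ge e^{(\la\alpha_*-\eta)t}$ have probability at most $Ce^{-(\la\alpha_*-\eta)t}$. Theorem \ref{gap}, applied to the indicators of these sets, gives
\[
G(t)\le o(1)+Ce^{\la t/2}e^{-(\la\alpha_*-\eta)t}\sum_{u,v\ge ct}\kappa(u,v)
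\le o(1)+Ce^{(\la/2-\la\alpha_*+\eta-c)t},
\]
with $c$ independent of $\eta$. Hence $\alpha_*<1/2$.
\end{proof}

\section{The weight on the level of the scores}

High-scoring rectangles come in clumps, and we count one in each. A rectangle {\em beats} another if it has a larger score, or the same score and lexicographically smaller corners, the lower left corner being compared first. An {\em $R$-peak} is a rectangle that is not beaten by any rectangle at displacement at most $R$. Let $q_R(W)$ be the conditional probability that a rectangle is an $R$-peak, given that its content is $W$, and put
\[
N_R(t)=\sum_{S(W)=t}w(W)\,q_R(W)\le G(t).
\]

\begin{thm}\label{peaks}
For every $R$, the function $N_R(t)$ converges as $t\to\infty$ along each residue class modulo $h$.
\end{thm}

The proof occupies the rest of this section. We introduce two types of local patterns whose exchange shifts the score by a known amount. This device goes back to Kesten \cite{Ke}. The work lies in showing that the exchange does not disturb the optimal paths.

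Fix $R$, and a letter $a_0$ that minimizes $s(a,a)$. Let $\beta$ be one of the pairs $(a,a)$ with $a\in E$, $(a_0,\emptyset)$ or $(a_0a_0,\emptyset)$, and put $g=S(\beta)$. The possible values of $g$ generate the group $h\Z$.

For large $r$ choose a word $z=z_1z_2z_3z_4$, with $|z_i|=r$, such that
\begin{itemize}
\item[(Z1)] no word of length $\lceil r^{1/10}\rceil$ occurs at two places in $z$;
\item[(Z2)] every factor $z'$ of $z$ satisfies $\varphi(z')\le r^3$.
\end{itemize}
A random word satisfies (Z1) with high probability by a union bound, and (Z2) by Markov's inequality and $Z_n\le C$. Put
\[
D_i=(z_i,z_i),\qquad B_0=D_2D_3,\qquad B_1=D_2\beta D_3,\qquad T_\sigma=D_1B_\sigma D_4\quad(\sigma=0,1).
\]
Then $S(B_1)=S(B_0)+g$. For $\beta=(a,a)$ this is (F4). For $\beta=(a_0^j,\emptyset)$, every path opens a gap and has at least $j$ horizontal steps, each of which loses at least $\delta+s(a_0,a_0)/2$ against $\|x\|+\|y\|$. Since $w((a,a))<1$ by Lemma \ref{basic}, the weights $w(B_\sigma)$ and $w(T_\sigma)$ tend to zero as $r\to\infty$.

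In this section $o(1)$ refers to $r\to\infty$, and is uniform in the score variables.

A path for $PT_\sigma Q$ is {\em anchored} if it contains a step of the main diagonal of each of $D_1,\dots,D_4$. The couple $(P,Q)$ is {\em good} if, for both values of $\sigma$, every path with score at least $S(PT_\sigma Q)-\sqrt r$ is anchored. Otherwise it is {\em bad}. We write
\[
\hat w_\sigma(P,Q)=w(PD_1)\,w(B_\sigma)\,w(D_4Q)\ge w(P)\,w(D_1)w(B_\sigma)w(D_4)\,w(Q).
\]

\begin{lem}\label{tag}
For large $r$ and all $t_1,t_2$, with sums over the couples with $S(P)=t_1$ and $S(Q)=t_2$,
\begin{align}
\sum\hat w_\sigma(P,Q)\,1_{\{(P,Q)\text{ bad}\}}&\le e^{-\sqrt r}\,w(T_0),\label{bad}\\
\sum w(P)w(Q)\,1_{\{S(PT_0Q)>t_1+t_2+S(T_0)+r^{1/4}\}}&=o(1).\label{excess}
\end{align}
\end{lem}

\begin{proof}
Let $t^*=t_1+t_2+C_0r$, with $C_0$ so large that $t^*$ exceeds both $S(PD_1)+S(B_\sigma)+S(D_4Q)$ and $t_1+t_2+S(T_0)+r$. Let $\Xi$ be the best score of a path for $PT_0Q$ or $PT_1Q$ that is not anchored. We shall prove
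\begin{align}
\sum p(P)p(Q)\,e^{\la\min(\Xi,t^*)}&\le r^Ce^{\la(S(T_0)-r^{3/4})},\label{xi}\\
\sum p(P)p(Q)\,e^{\la\min(S(PT_0Q),t^*)}&\le r^Ce^{\la S(T_0)}.\label{all}
\end{align}
A bad couple has $S(PT_\sigma Q)\le\Xi+\sqrt r+C$ for both $\sigma$. So \eqref{xi} implies \eqref{bad}. Markov's inequality and \eqref{all} imply \eqref{excess}.

Consider a path for $PT_\sigma Q$. Its last point in the rectangle of $P$ is at some distance $a$ from the upper right corner. Its first point in the rectangle of $Q$ is at some distance $b$ from the lower left corner. The {\em middle part}, between these points, is a path for $T_\sigma$ extended by $a$ letters of one word of $P$ and $b$ letters of one word of $Q$. We treat each choice of $\sigma$, $a$, $b$ and of these two words separately.

What remains of $P$ and $Q$ has scores within $Ca$ of $t_1$ and within $Cb$ of $t_2$. As $G$ is bounded, the contribution of our choice is at most
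\begin{equation}\label{mid}
C(a+1)(b+1)\,\E e^{\la S_{\rm mid}}.
\end{equation}
Here the $a+b$ extra letters are independent with law $p$. The quantity $S_{\rm mid}$ is the best score of a middle part, which for \eqref{xi} must not be anchored.

{\em The case $a+b\le r^2$.} Cut the middle part where it first meets each of the four lines bounding the rectangle of $T_\sigma$. There are at most $r^C$ choices of cutting points, and at most five pieces. Apart from at most one {\em inner} piece, which lies in that rectangle, each piece aligns extra letters with extra letters or with a factor of a word of $T_\sigma$. Different pieces use different extra letters. By Lemma \ref{basic}, (Z2) and (F2), each of these pieces contributes a factor of at most $Cr^3$ to the expectation.

By (F4) the inner piece scores at most $S(T_0)+C$. Suppose that it has no step on the main diagonal of $D_i$, and consider the $r$ letters of $z_i$ in the first word. By (Z1), a run of consecutive matches of these letters has length at most $Cr^{1/10}$. Hence the number of these letters outside the inner piece, plus the number of its steps that are not matches, is at least $cr^{9/10}$. By (F4) the inner piece then scores at most $S(T_0)-r^{3/4}$. This is also true if it is absent. So the case $a+b\le r^2$ obeys both bounds.

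{\em The case $a+b>r^2$.} Deleting the letters of $T_\sigma$ changes the score by at most $Cr$. If all extra letters belong to the same word of $PT_\sigma Q$, then $S_{\rm mid}\le Cr-\delta(a+b)$, and we use \eqref{mid}. Otherwise the path scores at most $S^{a,b}+Cr$ for a bypass of $PQ$. We then bound the minimum by the average of its two arguments and use Lemma \ref{bypass}. Either way the contribution is at most $e^{Cr-c(a+b)}$. The sum over $a+b>r^2$ is at most $1$, which is negligible because $S(T_0)\ge4r$.
\end{proof}

\begin{defn}
A {\em site} of $W$ is a factorization $W=PT_\sigma Q$ for which every optimal path is anchored. Its {\em type} is $\sigma$ and its {\em level} is $S(PD_1)$. It is good or bad according as $(P,Q)$ is.
\end{defn}

\begin{lem}\label{sites}
Let $W=PT_\sigma Q$ be a site.
\begin{itemize}
\item[(a)] The optimal paths of $W$ are the concatenations of optimal paths of $PD_1$, $B_\sigma$ and $D_4Q$, and the three scores add up to $S(W)$. In particular $w(W)=\hat w_\sigma(P,Q)$.
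\item[(b)] The other sites of $W$ are precisely the sites of $PD_1$ and those of $D_4Q$.
\item[(c)] For large $r$ there are functions $q^-,q^+$ with values in $[0,1]$ such that $q_R(W)=q^-(P)q^+(Q)$ whenever the site is good. They do not depend on $\sigma$.
\end{itemize}
\end{lem}

\begin{proof}
(a) By (F4), an optimal path follows the main diagonal between a step in $D_1$ and a step in $D_2$, and likewise between $D_3$ and $D_4$. So it passes through both corners of $B_\sigma$ with diagonal steps on either side. Now use (F1).

(b) By (Z1), the word $z_1$ occurs in the words of $T_0$ and $T_1$ only as a prefix, and the first word of $T_0$ is not a prefix of that of $T_1$. If two sites start at the same place of $x$, they therefore have the same type, and by (a) they coincide. Otherwise the later one starts in $x$ beyond the end of the earlier $B_\sigma$. An optimal path passes through the corners of both middle pairs, so the later site also starts later in $y$, and thus again beyond the end of the earlier $B_\sigma$. Hence two sites can overlap only in the $D_4$ of the first and the $D_1$ of the second. Every other site of $W$ thus lies in $PD_1$ or in $D_4Q$, and the claim follows from (a).

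(c) Let $V$ have content $W$, and let $V'$ be at displacement at most $R$ with $S(V')\ge S(V)$. By (F2), an optimal path of $V'$ can be turned into a path of $V$ at a loss of at most $CR\le\sqrt r$, without new diagonal steps. Since the site is good, the path of $V'$ is anchored. As in (a), $S(V')$ is then the sum of the scores to the left of, inside, and to the right of $B_\sigma$. For any other $V'$ at displacement at most $R$, this sum is a lower bound for $S(V')$.

So $V$ is an $R$-peak if and only if two conditions hold. No move of the lower left corner by at most $R$ raises the left score, or keeps it while making the corner lexicographically smaller. The same holds for the upper right corner and the right score. These conditions involve disjoint sets of letters and do not involve $B_\sigma$.
\end{proof}

Put $\ell=\lceil r^2/w(T_0)\rceil$. A {\em band} is an interval of levels of the form $[t_1,t_1+\ell]$. Fix a band and a number $t$. By (F2) and \eqref{bad}, the triples $(P,Q,\sigma)$ with $S(PD_1)$ in the band and $S(PD_1)+S(B_\sigma)+S(D_4Q)=t$ satisfy
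\begin{equation}\label{badband}
\sum\hat w_\sigma(P,Q)\,1_{\{(P,Q)\text{ bad}\}}\le Cr^2\ell e^{-\sqrt r}w(T_0)=o(1).
\end{equation}
So a band rarely contains a bad site. We show next that it usually contains a site.

\begin{lem}\label{pattern}
Let $0\le t_1\le t-\ell$. The set $\mathcal B$ of pairs of score $t$ that have no site with level in $[t_1,t_1+\ell]$ has weight $o(1)$.
\end{lem}

\begin{proof}
Along an optimal path the running score goes from $0$ to $t$. It increases only at diagonal steps, and by at most $C$ each time. So every $W\in\mathcal B$ has at least $c\ell$ factorizations $W=PQ$ with $S(P)+S(Q)=t$ and with $S(P)$ in the middle third of the band. These couples have total weight at least $c\ell\,w(\mathcal B)$.

Discard the couples that are bad, that are not $r^{1/4}$-pinned, or that are counted in \eqref{excess}. By Lemmas \ref{bypass} and \ref{tag} we lose a weight of $\ell\cdot o(1)$. Map each remaining couple to $W'=PT_0Q$. Then $w(W')\ge w(T_0)w(P)w(Q)$, the difference $S(W')-t-S(T_0)$ lies in $[0,r^{1/4}]$, and the inserted $T_0$ is a site of $W'$.

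We claim that $W'$ has at most two preimages. Among three sites the first and the last are disjoint, by Lemma \ref{sites}(b). So otherwise there are preimages $(P,Q)$ and $(P',Q')$ such that the copy of $T_0$ inserted in the second lies within $Q$. Take any optimal path of $W=PQ$. By pinning it uses a bypass of size at most $r^{1/4}$. Replace its part between the two points of the bypass by a gap to the junction, the diagonal of $T_0$, and another gap. This gives a path for $W'$ with the same diagonal steps in $Q$, and with score at least $S(W')-Cr^{1/4}$. Since $(P',Q')$ is good, this path is anchored at the second copy of $T_0$.

That copy is therefore a site of $W$. Its level is $t-S(B_0)-S(D_4Q')=S(P')+O(r)$, which lies in the band because $\ell\ge r^2$. This contradicts $W\in\mathcal B$ and proves the claim. As $G$ is bounded, we conclude that
\[
w(T_0)\,\ell\,\bigl(c\,w(\mathcal B)-o(1)\bigr)\le Cr^{1/4}.
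\]
The lemma follows from $w(T_0)\ell\ge r^2$.
\end{proof}

Once some sites have been marked, the score is an affine function of the empirical distribution of their types. The Gaussian fluctuations of that distribution smooth out the weight.

\begin{lem}\label{smooth}
We have $N_R(t+h)-N_R(t)\to0$ as $t\to\infty$.
\end{lem}

\begin{proof}
It suffices to prove this with $g$ in place of $h$, for each $\beta$. Fix $J$ and consider the bands $[2j\ell,(2j+1)\ell]$ for $j=1,\dots,J$. Call $W$ {\em regular} if each band contains the level of a site, all sites with levels in the bands are good, and no site has its level within $|g|$ of an endpoint of a band. Among the pairs of score $t$, those with a site at a prescribed level have weight at most $Cw(B_0)=o(1)$. By \eqref{badband} and Lemma \ref{pattern}, the irregular pairs of any score $t\ge(2J+1)\ell$ therefore have weight $o(1)$.

In a regular pair, mark the first site of each band. By Lemma \ref{sites}, switching the type of a marked site from $0$ to $1$, or back, preserves the sites, the marks and $q_R$. It changes the score by $\pm g$ and multiplies the weight by $w(\beta)^{\pm1}$. Call $W$ {\em stable} if it is regular and stays regular under every sequence of such switches.

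Each irregular pair can be reached in this way from at most $2^J$ pairs, whose weights are at most $C^J$ times its own. So the unstable pairs of any score $t\ge(2J+2)\ell$ have weight $o(1)$. The stable pairs split into classes of $2^J$ elements. Within a class, the normalized weight makes the types independent, each equal to $1$ with probability $w(\beta)/(1+w(\beta))$. Let $b_J$ be the corresponding binomial law. Then
\[
N_R(t)=\sum_kb_J(k)F(t-gk)+o(1)\qquad\text{for }t\ge(2J+2)\ell.
\]
Here $F(u)$ is the total of $w\,q_R$ over the classes whose element with all marked types $0$ has score $u$.

The sum over $k$ is at most $G(t)\le C$ for every $t$, and hence $F\le C(J+1)$. For $k$ within $J^{2/3}$ of the mean we have $|b_J(k+1)-b_J(k)|\le CJ^{-1/3}b_J(k)$. For the other $k$, both terms are at most $Ce^{-cJ^{1/3}}$. Thus
\[
\limsup_{t\to\infty}|N_R(t+g)-N_R(t)|\le CJ^{-1/3}+o(1).
\]
Let $r\to\infty$ and then $J\to\infty$.
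\end{proof}

\begin{proof}[Proof of Theorem \ref{peaks}]
Let $t_1\ge0$ and $t\ge\ell$. We decompose a pair of score $t_1+t$ at its first site in the band $[t_1,t_1+\ell]$. For $0\le d\le\ell$, let $A^-(t_1,d)$ be the sum of $w(PD_1)q^-(P)$ over those $P$ for which $PD_1$ has score $t_1+d$ and no site in this band. Let $A^+(u)$ be the sum of $w(D_4Q)q^+(Q)$ over $S(D_4Q)=u$. Both are at most $\sup G$. Lemmas \ref{sites} and \ref{pattern} and the estimate \eqref{badband} give
\[
N_R(t_1+t)=\sum_{d=0}^{\ell}A^-(t_1,d)\sum_{\sigma}w(B_\sigma)\,A^+\bigl(t-d-S(B_\sigma)\bigr)+o(1).
\]
Indeed, the good triples on the right correspond exactly to the pairs whose first site in the band is good.

Given $\eta>0$, fix $r$ so that the error is at most $\eta$. The vectors $A^-(t_1,\cdot)$ lie in a bounded subset of $\mathbb R^{\ell+1}$. So there is a finite set of nonnegative multiples of $h$ with the following property: for every nonnegative multiple $t_1$ of $h$ it contains some $t_1'$ with
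\[
\sup_{t\ge\ell}|N_R(t_1+t)-N_R(t_1'+t)|\le3\eta.
\]
By Lemma \ref{smooth}, for large $t$ we have $|N_R(t_1'+t)-N_R(t)|\le\eta$ for all $t_1'$ in this finite set. Then $|N_R(t_1+t)-N_R(t)|\le4\eta$ for all $t_1$ as above. This is the Cauchy criterion along each residue class.
\end{proof}

\section{The limit law on the level of the sequences}

We use the following form of the Chen--Stein bound \cite[Theorem 1]{AGG}. Let $(I_V)$ be a finite family of indicators. Suppose that each index $V$ has a set of neighbours, containing $V$, such that $I_V$ is independent of the family of indicators of all non-neighbours. Then
\[
\Bigl|\P\Bigl(\sum_VI_V=0\Bigr)-\exp\Bigl(-\sum_V\E I_V\Bigr)\Bigr|\le b_1+b_2.
\]
Here $b_1$ is the sum of $\E I_V\,\E I_{V'}$ over all $V$ and all neighbours $V'$, and $b_2$ is the sum of $\E I_VI_{V'}$ over all $V$ and all neighbours $V'\ne V$. As in \cite{DKZ}, we first remove the words of atypical composition.

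\begin{proof}[Proof of Theorem \ref{main}]
Let $\bar N_R$ be the function of period $h$ with $N_R(t)-\bar N_R(t)\to0$, and define
\[
K_R(t)=\sum_{j\ge0}e^{-\la j}\bar N_R(t+j),\qquad K(t)=\lim_{R\to\infty}K_R(t).
\]
The limit exists because $K_R$ decreases in $R$. The function $K(t)e^{-\la t}$ is nonincreasing.

\smallskip
{\em Positivity of $K$.} A rectangle of score $t$ has sides at least $ct$. For large $t$ it therefore meets all rectangles at a given bounded displacement, and Lemma \ref{overlap} yields $K\ge K_R-Ce^{-cR}$.

Suppose that $V$ has score $t$ and meets no rectangle of score at least $t$ at displacement larger than $R$. Then the best rectangle within displacement $R$ of $V$ is an $R$-peak. A given peak arises in this way from at most $(2R+1)^4$ rectangles $V$. By translation invariance and Lemma \ref{overlap}, for large $t$,
\[
G(t)-Ce^{-cR}\le(2R+1)^4\sum_{j\ge0}e^{-\la j}N_R(t+j).
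\]
Since $\limsup G>0$, we get $\max K_R\ge cR^{-4}$ for large $R$, and so $\max K>0$. By periodicity and monotonicity, $K$ is positive everywhere.

\smallskip
{\em Part (i).} Both terms in the assertion are monotone in $t$. So it suffices to treat sequences $t=t(m,n)$ for which $mne^{-\la t}$ stays in a compact subset of $(0,\infty)$. Constants may depend on this subset. For some $\eta>0$ we eventually have
\[
\min(m,n)\ge e^{(\la\alpha_*+2\eta)t}.
\]
Consider the rectangles $V\subset[0,m]\times[0,n]$ whose content has total length at most $t^2$. Let $I_V$ indicate that $V$ is an $R$-peak, that $S(V)\ge t$, and that both words of $V$ satisfy $\varphi\le e^{(\la\alpha_*+\eta)t}$. By Theorems \ref{conc} and \ref{peaks}, the bound \eqref{ball} and dominated convergence,
\[
\sum_V\E I_V=mn\,e^{-\la t}K_R(t)+o(1).
\]
If $\sum I_V>0$, then $M_{m,n}\ge t$. Conversely, if $M_{m,n}\ge t$, the best rectangle in the box is counted, unless it is too long, violates the bound on $\varphi$, or comes within $R$ of the boundary. The expected number of such rectangles with score at least $t$ tends to zero, by \eqref{ball}, Theorem \ref{conc} and Proposition \ref{bounded} respectively.

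Call two rectangles neighbours if their projections on one of the two axes are within distance $2R$. Since $G$ is bounded, $b_1\le Ct^2(m+n)e^{-\la t}\to0$.

We split $b_2$. Distinct $R$-peaks have displacement larger than $R$, so by Lemma \ref{overlap} the rectangles that meet contribute at most $Ce^{-cR}$. In the remaining terms the projections are close on one axis and disjoint on the other. Suppose that they are disjoint on the $Y$-axis, the other case being symmetric. Condition on $X$ and on the letters of $Y$ in $V$. By Markov's inequality and the bound on $\varphi$, the conditional probability of $I_{V'}=1$ is at most $e^{-\la t}e^{(\la\alpha_*+\eta)t}$. For each $V$ there are at most $Ct^6n$ choices of $V'$. These terms therefore contribute at most
\[
Ct^6ne^{-\la t}e^{(\la\alpha_*+\eta)t}\le Ct^6\,\frac{e^{(\la\alpha_*+\eta)t}}m\longrightarrow0.
\]
We have shown that
\[
\limsup\bigl|\P(M_{m,n}<t)-\exp(-K_R(t)\,mn\,e^{-\la t})\bigr|\le Ce^{-cR},
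\]
and $R\to\infty$ gives (i).

\smallskip
{\em Part (ii).} By symmetry let $m\le n$. Since $mne^{-\la t}$ is bounded, for some $\eta>0$ we eventually have $m\le e^{(\la\alpha_*-2\eta)t}$. By \eqref{ball} and Theorem \ref{conc}, with probability tending to one every rectangle of score at least $t$ in the box has total length at most $t^2$, and its first word satisfies $\varphi\ge e^{(\la\alpha_*-\eta)t}$. By Markov's inequality and $Z_u\le C$, the probability that $X_1\cdots X_m$ contains such a word is at most $Cmt^2e^{-(\la\alpha_*-\eta)t}$. This tends to zero, which proves (ii).
\end{proof}

\end{document}
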